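\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title{Exact and asymptotic enumeration of triangulations\\ with multiple boundaries in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Krikun's formula for planar triangulations with holes to orientable
surfaces of any genus. For large genus we obtain an explicit product formula
whose relative error tends to zero uniformly in the number of edges, the number
of holes and their lengths. The proofs use an identity of Kontsevich and an
estimate of Guo, Yang and Zagier.
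\end{abstract}

\section{Introduction}
\subsection{Definitions}
A \emph{map} of genus $g$ is a connected graph, cellularly embedded in the closed
oriented surface of genus $g$ and considered up to orientation-preserving
homeomorphism. Loops and multiple edges are allowed. A \emph{triangulation with
holes} is a map in which some faces, the \emph{holes}, are marked and are bounded
by pairwise vertex-disjoint simple cycles, while all other faces have degree $3$.

It is convenient to regard each vertex that lies on no boundary as a
\emph{hole of length zero}. For $\alpha=(\alpha_1,\dots,\alpha_N)\in\mathbb Z_{\ge0}^N$,
$N\ge1$, let $T_g(\alpha)$ be the number of triangulations of genus $g$ whose holes,
in this wider sense, are labelled $1,\dots,N$ and have lengths
$\alpha_1,\dots,\alpha_N$. Each triangulation is counted with weight
$1/|\mathrm{Aut}|$. We put
\[
m=\alpha_1+\dots+\alpha_N,\qquad k=2g-2+N .
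\]
By Euler's formula the number of edges is $n=2m+3k$. We assume $k\ge1$, which is
automatic when $g\ge1$, and define $R_g(\alpha)$ by
\begin{equation}\label{R}
T_g(\alpha)=\frac{4^k(2m+3k-2)!!}{(2m+k)!!}\,\prod_{i=1}^N\binom{2\alpha_i}{\alpha_i}\cdot R_g(\alpha).
\end{equation}

Rooted maps have no automorphisms. Hence the number of triangulations with $n$ edges
and $r+1$ labelled holes of positive lengths $\alpha_0,\dots,\alpha_r$, rooted on the
hole of index $0$, is
\begin{equation}\label{rooted}
\frac{\alpha_0}{v!}\,T_g(\alpha_0,\dots,\alpha_r,\underbrace{0,\dots,0}_{v}),
\qquad v=k+1-r-2g .
\end{equation}
In this notation the main theorem of Krikun \cite{Kr} reads $R_0=1$. Similarly, the
number of rooted triangulations with $3k$ edges and no boundary is
$\tau(k,g)=6k\,T_g(0,\dots,0)/N!$.

\subsection{Main results}
We first compute $R_g$ exactly. Write
\[
[\alpha]_d=(2\alpha+1)(2\alpha+3)\cdots(2\alpha+2d-1),\qquad [\alpha]_0=1,
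\]
and let $e_s$ be the elementary symmetric polynomial of degree $s$. For
$d\in\mathbb Z_{\ge0}^N$ put
\[
s(d)=\#\{i:d_i\ge1\},\qquad l(d)=\#\{i:d_i\ge2\},\qquad H(d)=\sum_i(d_i-1)_+ ,
\]
and let $d^*$ be the list of those entries of $d$ that are at least $2$. The symbol
$\langle d\rangle_g$ denotes the intersection number
$\int_{\overline{\mathcal M}_{g,N}}\psi_1^{d_1}\cdots\psi_N^{d_N}$.

\begin{theorem}\label{T1}
We have $R_0(\alpha)=1$,
\[
R_1(\alpha)=\frac1{24}\Big(2m+k-\sum_{s=2}^N\frac{(s-2)!\,(2m+k)!!}{(2m+k+2s-2)!!}\,
e_s(2\alpha_1+1,\dots,2\alpha_N+1)\Big),
\]
and for $g\ge2$, writing $s=s(d)$ and $l=l(d)$,
\begin{equation}\label{exact}
R_g(\alpha)=\sum_{\substack{d\in\mathbb Z_{\ge0}^N\\ H(d)=3g-3}}
\langle d^*\rangle_g\,\frac{(2g-4+s)!}{(2g-4+l)!}\,
\frac{(2m+k)!!}{(2m+k+4g+2s-6)!!}\prod_{i=1}^N[\alpha_i]_{d_i}.
\end{equation}
\end{theorem}

For each genus, \eqref{exact} contains one rational constant per partition of $3g-3$,
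whatever the size and the number of holes. For $g=2$ these are
$\langle4\rangle_2=\frac1{1152}$, $\langle2,3\rangle_2=\frac{29}{5760}$ and
$\langle2,2,2\rangle_2=\frac7{240}$, which gives for instance $\tau(3,2)=105$ and
$\tau(4,2)=8112$. Any exact formula must encode these constants, since by
\eqref{poly} below they are leading coefficients of the polynomials
$4^{-k}T_g(\alpha)/\prod\binom{2\alpha_i}{\alpha_i}$.

Our principal result is that the product form of the planar formula nevertheless
returns in large genus, with no restriction on the other parameters. For $0<z<1$ let
\begin{equation}\label{W}
W_0(z)=\frac{1}{2\sqrt z}\log\frac{1+\sqrt z}{1-\sqrt z},\qquad
W_\alpha(z)=\frac1{2\alpha\gamma_\alpha}\sum_{j=0}^{\alpha-1}\gamma_j(1-z)^{j-\alpha}
\quad(\alpha\ge1),
\end{equation}
where $\gamma_j=4^{-j}\binom{2j}j$, and let
\[
G(z)=\sum_{i=1}^N\Big(\frac{1+zW_{\alpha_i}'(z)}{W_{\alpha_i}(z)}-1\Big).
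\]
We shall see that $G$ increases from $0$ to $\infty$. For $g\ge2$ define $z$,
$\Lambda$ and $\nu$ by
\begin{equation}\label{saddle}
G(z)=3g-3,\qquad
\Lambda=k-\sum_{i=1}^N\frac{3+(2\alpha_i+1)z}{3W_{\alpha_i}(z)},\qquad
\nu=\frac{(3g-3)^2}{zG'(z)} .
\end{equation}

\begin{theorem}\label{T2}
As $g\to\infty$, uniformly over all $N\ge1$ and all $\alpha\in\mathbb Z_{\ge0}^N$,
\begin{equation}\label{asym}
R_g(\alpha)\sim\frac{\sqrt{2\Lambda/\pi}}{g-1}\;\frac{\nu^\nu e^{-\nu}}{\Gamma(\nu)}\;
\frac{(1-2z/3)^{(2m+k+1)/2}}{(4z)^g}\;\prod_{i=1}^NW_{\alpha_i}(z).
\end{equation}
Moreover, for all $g\ge2$ and all $\alpha$ the ratio of the two sides lies between two
positive absolute constants.
\end{theorem}

To our knowledge this is new even without boundaries. In that case it takes the
following form, which covers in particular a genus proportional to the size.

\begin{corollary}\label{C1}
Let $N=k+2-2g$, and let $z\in(0,1)$ solve $N/k=3(1-z)W_0(z)/(3-2z)$. If $g\to\infty$
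and $N/\log g\to\infty$, then
\[
\tau(k,g)\sim\frac{2\sqrt6}{\pi}\Big(\frac1{1-z}-\frac{3g-3}{Nz^2}\Big)^{-1/2}
\Big(\frac{12k}e\Big)^k\,\frac{(3-2z)^{(k+1)/2}\,W_0(z)^N}{(4z)^g\,N!}.
\]
\end{corollary}

\subsection{Related work}
Besides the planar formula, \cite{Kr} contains recursive equations in every genus and
the generating functions for one hole in genus $1$ and $2$; the general non-planar case
is left open there. Bernardi and Fusy \cite{BF} proved the planar formula bijectively
and found planar analogues for quadrangulations and under girth constraints.

Maps with simple disjoint boundaries are now also called \emph{fully simple}. Borot and
Garcia-Failde \cite{BG} related them to the matrix model with external field and
conjectured that they obey topological recursion. This was proved in \cite{BCG}, by
means of generalized Kontsevich graphs, and in \cite{BDKS}. It determines the
generating functions recursively in the genus and the number of boundaries. For a cubic
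potential the matrix model is a shift of Kontsevich's \cite{Ko}, and
Lemma~\ref{core} can be read as the combinatorial form of this fact. The pruning
argument behind it is classical (see e.g.\ \cite{Ok}). Lemma~\ref{npoint} is a
coefficientwise version of the expansion of Itzykson and Zuber \cite{IZ}.

The asymptotics of $\tau(k,g)$ for fixed $g$ is due to Gao \cite{Gao}. For $g$
proportional to $k$, Budzinski and Louf \cite{BL} used the Goulden--Jackson recurrence
\cite{GJ} and local limits to determine $\tau(k,g)$ up to a factor $e^{o(k)}$. Their
parameter $h$ corresponds to $(1-z)/4$, and the finite sums in \eqref{W} already occur
in the description of the limiting hyperbolic triangulations \cite{Bu}. Lions \cite{Li}
obtained local limits and ratio estimates in the presence of boundaries of total length
$o(k)$. Elvey Price, Fang, Louf and Wallner \cite{EFLW} gave asymptotic equivalents for
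one-face maps in all regimes. They discuss the same problem for triangulations, where
the quadratic recurrence is beyond their method.

Aggarwal \cite{Ag} found the large genus asymptotics of $\langle d\rangle_g$ for
$N=o(\sqrt g)$. Guo, Yang and Zagier \cite{GYZ} removed the restriction on $N$ when no
$d_i$ vanishes, and their theorem is an essential input for Theorem~\ref{T2}. They also
treat vanishing indices, but with an additive error that does not give the order of
magnitude when there are many of them. This is why we first eliminate the zeros
exactly. For related uniform results on Weil--Petersson volumes see \cite{LX,WP}.

\subsection{Plan of the paper}
Section~\ref{S2} expresses $T_g$ through intersection numbers, and Section~\ref{S3}
deduces Theorem~\ref{T1}. In Section~\ref{S4} we attach a random variable to each hole
and estimate it uniformly in the length of the hole. Theorem~\ref{T2} and its corollary
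are proved in Section~\ref{S5}.

\section{Reduction to trivalent maps}\label{S2}
\subsection{Intersection numbers}
We use three known facts. The polynomial
$F_{g,N}(x)=\sum_d\langle d\rangle_g\,x_1^{d_1}\cdots x_N^{d_N}$ is symmetric and
homogeneous of degree $3g-3+N$, with $F_{0,3}=1$ and $F_{1,1}=x_1/24$.

First, for $N\ge2$ and $2g-3+N>0$ the string and dilaton equations \cite{Wi} state that
\begin{equation}\label{string}
[x_N^0]F_{g,N}=(x_1+\dots+x_{N-1})F_{g,N-1},\qquad
[x_N^1]F_{g,N}=(2g-3+N)F_{g,N-1}.
\end{equation}

Second, the main identity of Kontsevich \cite{Ko} is
\begin{equation}\label{kont}
\sum_X\frac1{|\mathrm{Aut}\,X|}\prod_{e}\frac2{\lambda_{e'}+\lambda_{e''}}
=4^k\sum_d\langle d\rangle_g\prod_{i=1}^N\frac{(2d_i-1)!!}{\lambda_i^{2d_i+1}} .
\end{equation}
Here $X$ runs over trivalent maps of genus $g$ with $N$ labelled faces, $e$ runs over
the edges of $X$, and $e',e''$ are the labels on the two sides of $e$. As usual,
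$(-1)!!=1$.

Third, let $d_1,\dots,d_l\ge2$ and $\sum(d_i-1)=3g-3$. By Lemma~1 and Theorem~1 of
\cite{GYZ}, the number $\langle d\rangle_g$ is positive and
\begin{equation}\label{gyz}
\langle d\rangle_g=\Big(\frac1\pi+O\Big(\frac1g\Big)\Big)
\frac{3^{2g-2+l}\,(2g-3+l)!}{4^g\prod_{i}(2d_i+1)!!},
\end{equation}
with an absolute implied constant.

\subsection{Triangulations with holes}
\begin{lemma}\label{core}
For $k\ge1$,
\begin{equation}\label{poly}
T_g(\alpha)=4^k\prod_{i=1}^N\binom{2\alpha_i}{\alpha_i}\;
\sum_d\langle d\rangle_g\prod_{i=1}^N[\alpha_i]_{d_i}.
\end{equation}
\end{lemma}

\begin{proof}
The boundaries are simple and disjoint, so deleting the interiors of the holes leaves a
surface with boundary, obtained from oriented triangles by gluing some of their sides in
pairs. Conversely, any connected gluing of this kind is a surface with boundary, and
capping it with discs gives a triangulation with holes.

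Put a vertex in each triangle, draw an edge across each glued side, and draw a pendant
edge towards each free side. This is a bijection, respecting automorphisms, onto the
maps of genus $g$ with vertices of degrees $1$ and $3$ and with $N$ labelled faces, the
$i$-th of which contains $\alpha_i$ leaves.

Such a map has $k\ge1$ more edges than vertices. Deleting leaves repeatedly and then
smoothing the vertices of degree $2$ therefore gives a trivalent map $X$. To reverse
the operation, one replaces each edge of $X$ by a path and grafts a planted binary tree
at each inner vertex of the path, on one of its two sides. Let $x_i$ mark the leaves in
face $i$. The series of trees in that face satisfies $B_i=x_i+B_i^2$, so
$B_i=(1-\lambda_i)/2$ with $\lambda_i=\sqrt{1-4x_i}$. An edge $e$ contributes
\[
\frac1{1-B_{e'}-B_{e''}}=\frac2{\lambda_{e'}+\lambda_{e''}} .
\]
By the orbit-stabilizer formula, $\sum_\alpha T_g(\alpha)x^\alpha$ is thus the left side
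of \eqref{kont}. It remains to note that, for a single index,
\[
[x^\alpha]\frac{(2d-1)!!}{(1-4x)^{d+1/2}}=\frac{2^\alpha(2\alpha+2d-1)!!}{\alpha!}
=\binom{2\alpha}\alpha[\alpha]_d .\qedhere
\]
\end{proof}

\section{Exact coefficients}\label{S3}
\subsection{Removing the indices $0$ and $1$}
\begin{lemma}\label{npoint}
With $e_s=e_s(x_1,\dots,x_N)$ we have
\[
F_{0,N}=e_1^{N-3},\qquad 24F_{1,N}=e_1^N-\sum_{s=2}^N(s-2)!\,e_se_1^{N-s},
\]
and for $g\ge2$
\[
F_{g,N}=\sum_{H(d)=3g-3}\langle d^*\rangle_g\,\frac{(2g-4+s)!}{(2g-4+l)!}\;
x_1^{d_1}\cdots x_N^{d_N}\,e_1^{N-s}.
\]
\end{lemma}

\begin{proof}
The first two formulas are well known, but the same induction proves all three. Each
holds for the smallest admissible $N$. Both sides are symmetric, so it suffices to
compare the monomials with all exponents at least $2$, and to check that the right sides
satisfy \eqref{string}.

For $g\le1$ the degree is too small for such monomials to occur. For $g\ge2$ and $s<N$,
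the factor $e_1^{N-s}$ cannot supply exponent $2$ to each of the $N-s$ missing
variables. Only the terms with $d=d^*$ remain, and they have the right coefficient.

The first equation in \eqref{string} is clear in all cases, as is the second for $g=0$.
For $g=1$ the coefficient of $x_N^1$ is, in the remaining variables,
\[
Ne_1^{N-1}-e_1^{N-1}-\sum_{s=2}^{N-1}\big((s-2)!\,(N-s)+(s-1)!\big)e_se_1^{N-1-s},
\]
which is $N-1$ times the expression for $N-1$ variables. For $g\ge2$, the term indexed by
$d\in\mathbb Z_{\ge0}^{N-1}$ arises from $(d,0)$ with the factor $N-s$ and from $(d,1)$
with the factor $2g-3+s$. These add up to $2g-3+N$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}
Let $\mathcal L$ be the linear form sending $x_1^{d_1}\cdots x_N^{d_N}$ to
$\prod[\alpha_i]_{d_i}$. The sum in \eqref{poly} is $\mathcal L(F_{g,N})$. Since
$[\alpha]_{d+1}=(2\alpha+1+2d)[\alpha]_d$, every homogeneous $P$ satisfies
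\[
\mathcal L(e_1P)=(2m+N+2\deg P)\,\mathcal L(P).
\]
Now $2m+N+2(3g-3+N)=n$. So if $e_1^jP$ has degree $3g-3+N$, then
\[
\mathcal L(e_1^jP)=\frac{(n-2)!!}{(n-2j-2)!!}\,\mathcal L(P).
\]
For $j=N-s$ we have $n-2j-2=2m+k+4g+2s-6$. Applying this to each term in
Lemma~\ref{npoint}, with $s=3$ and $P=1$ when $g=0$, proves the theorem. \qed

\section{Auxiliary random variables}\label{S4}
From now on $g\ge2$, $M=3g-3$ and $\eps=1-z$. Unless stated otherwise, $c$ and $C$ are
positive absolute constants that may change from line to line, and $A\asymp B$ means
$cB\le A\le CB$.

\subsection{Moment identities}
The functions \eqref{W} are analytic at $0$ and satisfy
\begin{equation}\label{ode}
2z(1-z)W_\alpha'+\big(1-(2\alpha+1)z\big)W_\alpha=1 .
\end{equation}
For $\alpha\ge1$ this is a telescoping sum, because $(2j+2)\gamma_{j+1}=(2j+1)\gamma_j$.
Comparing coefficients gives
\[
W_\alpha(z)=\sum_{d\ge0}w_\alpha(d)z^d,\qquad w_\alpha(d)=\frac{[\alpha]_d}{(2d+1)!!}.
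\]
Let $d_1,\dots,d_N$ be independent, with
$\P(d_i=d)=w_{\alpha_i}(d)z^d/W_{\alpha_i}(z)$. Then $s$, $l$ and $H$ become random
variables. Put
\[
h_i=(d_i-1)_+,\quad G_i=\E h_i,\quad p_i=1-q_i=\P(d_i\ge1),\quad L_i=\P(d_i\ge2).
\]
The definitions give $G(z)=\sum G_i=\E H$ and $\Lambda=2g-2+\sum L_i$. Applying
$z\frac{d}{dz}$ to the mean of a function of $d_i$ gives its covariance with $d_i$, so
\begin{equation}\label{der}
zG_i'=\Var h_i+q_iG_i,\qquad zp_i'=q_i(G_i+p_i).
\end{equation}
Thus $G$ is strictly increasing. It vanishes at $0$, and \eqref{W} shows that it tends
to infinity at $1$. We fix $z$ by $G(z)=M$ and set
\[
a=m+\frac k2,\qquad \beta=\frac{2z}{3-2z},\qquad \sigma=\sum p_i,
\]
\[
K=2g-2+a\beta^2+\sum p_i^2,\qquad U=\sum q_iG_i,\qquad V=\Var H .
\]
By \eqref{der}, $\nu=M^2/(U+V)$.

\begin{lemma}\label{ident}
We have $a\beta=\sigma+2g-2$ and
\begin{equation}\label{det}
KV+U^2=\frac{\Lambda M^2}{(1-2z/3)\,\nu}.
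\end{equation}
Furthermore $\Lambda\asymp K\asymp g$, $0\le U\le M$ and $V\le Cg/\eps$.
\end{lemma}

\begin{proof}
Dividing \eqref{ode} by $W_{\alpha_i}$ gives
\begin{equation}\label{A}
2\eps G_i+(3-2z)p_i=(2\alpha_i+1)z .
\end{equation}
The sum over $i$ rearranges to $(3-2z)(\sigma+2g-2)=2za$, which is the first claim.
Multiplying \eqref{A} by $q_i$ gives
\begin{equation}\label{B}
2\eps q_iG_i+(3-2z)p_iq_i=3\P(d_i=1)=3(p_i-L_i).
\end{equation}
Applying $z\frac d{dz}$ to \eqref{A}, and using \eqref{der}, \eqref{A} and \eqref{B},
gives
\begin{equation}\label{C}
2\eps\Var h_i+(3-2z)q_iG_i=2G_i+3L_i .
\end{equation}
Sum \eqref{B} and \eqref{C} over $i$. Since
$K=2g-2+\beta(\sigma+2g-2)+\sigma-\sum p_iq_i$, the results are
\[
(3-2z)K=3\Lambda+2\eps U,\qquad (3-2z)U=3\Lambda-2\eps V .
\]
Hence $(3-2z)(KV+U^2)=3\Lambda(U+V)$, which is \eqref{det}. The bounds follow from these
two relations, because $\sum L_i$ and $U$ both lie between $0$ and $\sum G_i=M$.
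\end{proof}

\subsection{Uniform estimates}
For $y>0$ let $\P_y$ be the law with density $y^s/\E y^s$ with respect to $\P$. The
$d_i$ remain independent, and for $j\ge1$
\begin{equation}\label{tilt}
\P_y(d_i=j)=\kappa_i\,\P(d_i=j),\qquad \kappa_i=1+\frac{q_i(y-1)}{1+p_i(y-1)} .
\end{equation}
With $\varphi_\alpha(\zeta)=(W_\alpha(\zeta)-1)/\zeta$, the generating function of
$h_i$ is
\begin{equation}\label{pgf}
f_i(u)=\E_yu^{h_i}=\frac{1+yz\varphi_{\alpha_i}(zu)}{1+yz\varphi_{\alpha_i}(z)} .
\end{equation}

\begin{lemma}\label{est}
Let $|y-1|\le1/4$ and write $\alpha=\alpha_i$.
\begin{itemize}
\item[(a)] $\eps G_i\asymp\alpha z\min(1,\alpha z)$ if $\alpha\ge1$, and
$\eps G_i\asymp z^2/W_0(z)$ if $\alpha=0$.
\item[(b)] $|f_i(e^{\ii\theta})|\le(1+\theta^2/\eps^2)^{-c\eps G_i}$ for
$-\pi\le\theta\le\pi$.
\item[(c)] There is an absolute $\eta>0$ such that in the disc $|u-1|\le\eta\eps$ the
function $f_i$ has no zero and $|\log f_i(u)|\le C\eps G_i$.
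\end{itemize}
\end{lemma}

\begin{proof}
Put $\delta^2=4z\sin^2(\theta/2)$ and
\[
\chi=\log\frac{|1-ze^{\ii\theta}|}\eps=\frac12\log\Big(1+\frac{\delta^2}{\eps^2}\Big).
\]
By concavity of the logarithm, $\chi\ge cz\log(1+\theta^2/\eps^2)$. So (b) will follow from
\begin{equation}\label{bb}
|f_i(e^{\ii\theta})|\le\exp(-c\chi\,\eps G_i/z).
\end{equation}
We always take $\eta\le1/2$.

\smallskip\noindent\emph{Holes of length zero.} Here
\[
\varphi_0(\zeta)=\sum_{j\ge0}\frac{\zeta^j}{2j+3}=\frac12\int_0^1\frac{\sqrt t\,dt}{1-t\zeta}.
\]
The coefficients of $\varphi_0'$ lie in $[\frac15,\frac12]$, and
$G_i=z^2\varphi_0'(z)/W_0(z)$. This gives (a). It also gives
$|f_i(u)-1|\le C\eta z^2/W_0(z)\le C\eta$ in the disc, and hence (c) for small $\eta$.

For (b), use $|1-tze^{\ii\theta}|^2=(1-tz)^2+t\delta^2$, keep only $t\ge1/2$, and
substitute $x=1-tz$:
\[
\varphi_0(z)-|\varphi_0(ze^{\ii\theta})|\ge\frac cz\int_\eps^{\eps+z/2}
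\frac{\delta^2\,dx}{x(x^2+\delta^2)} .
\]
The integrand decreases, so this integral is at least half the integral over $[\eps,1]$.
The latter is at least $z\delta^2/5$, the integral over $[1,\infty)$ is at most
$\delta^2/2$, and the two add up to $\chi$. The right side is therefore at least $c\chi$.
Thus $|f_i(e^{\ii\theta})|\le1-cz\chi/W_0(z)$, which implies \eqref{bb}.

\smallskip\noindent\emph{Holes of positive length.} By \eqref{W},
$W_\alpha(\zeta)=\sum_{j=1}^\alpha\omega_j(1-\zeta)^{-j}$, where the $\omega_j$ are
positive, increasing and sum to $1$. Hence
\[
\varphi_\alpha(\zeta)=\sum_{j=1}^\alpha b_j(1-\zeta)^{-j},\qquad
\frac{\alpha-j+1}\alpha\le b_j=\omega_j+\dots+\omega_\alpha\le1 .
\]
Let $Z(\rho)=1+yz\sum b_j\rho^j$, so that $f_i(u)=Z(1/(1-zu))/Z(1/\eps)$. We claim that
\begin{equation}\label{Z}
\rho Z'(\rho)/Z(\rho)\asymp\alpha\min(1,\alpha z)\qquad(1\le\rho\le1/\eps).
\end{equation}
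The left side is a product of two nondecreasing functions of $\rho$. One is the mean of
$j$ under the weights $b_j\rho^j$. It is at most $\alpha$, and at least $\alpha/6$ at
$\rho=1$. The other is $1-1/Z(\rho)$. It is at least $c\min(1,\alpha z)$ at $\rho=1$,
and at $\rho=1/\eps$ it equals $\kappa_ip_i\le C\min(1,\alpha z)$, by \eqref{A}. This
proves \eqref{Z}.

At $y=1$ and $\rho=1/\eps$ the left side of \eqref{Z} equals $\eps G_i/z$, which gives
(a). Next, $\chi\le\log((1+z)/\eps)\le2\log(1/\eps)$, so $e^{-\chi/2}/\eps\ge1$. We have
$|f_i(e^{\ii\theta})|\le Z(e^{-\chi/2}/\eps)/Z(1/\eps)$, and integrating \eqref{Z}
gives \eqref{bb}.

For (c), put $\zeta=zu$. In the disc, $|(1-\zeta)/\eps-1|\le\eta z$ and
$|1-\zeta|\le1-z/2$. Suppose first that $\alpha z>A$, where $A\ge1$ is a large absolute
constant. From $\sum_{j\ge0}\gamma_j(1-\zeta)^j=\zeta^{-1/2}$ and
$\gamma_j\le\alpha^{-1/2}$ for $j\ge\alpha$ we get
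\[
W_\alpha(\zeta)=\frac{1+O(e^{-\alpha z/2})}{2\alpha\gamma_\alpha\,\zeta^{1/2}(1-\zeta)^{\alpha}},
\qquad |W_\alpha(\zeta)|\ge\frac{c\,e^{\alpha z/2}}{\sqrt{\alpha z}} .
\]
Also $1+yz\varphi_\alpha(\zeta)=(y/u)(W_\alpha(\zeta)+O(1))$. If $A$ is large enough,
$f_i(u)$ is therefore $u^{-3/2}(\eps/(1-\zeta))^\alpha$ times a factor within $1/2$ of
$1$. So $\log f_i(u)=O(\alpha z)=O(\eps G_i)$.

Fix such an $A$ and suppose that $\alpha z\le A$. Then
$|(\eps/(1-\zeta))^j-1|\le C\eta zj$ for $j\le\alpha$. By \eqref{Z} and (a),
$|f_i(u)-1|\le C\eta\,\eps G_i\le C\eta$. This gives (c) for small $\eta$.
\end{proof}

Multiplying over $i$, we obtain for $|y-1|\le1/4$
\begin{equation}\label{decay}
|\E_ye^{\ii\theta H}|\le(1+\theta^2/\eps^2)^{-cM\eps}\qquad(|\theta|\le\pi),
\end{equation}
and, by (c) and Cauchy's estimates,
\begin{equation}\label{taylor}
\log\E_ye^{\ii\theta H}=\ii\theta\,\E_yH-\frac{\theta^2}2\Var_yH
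+O\big(M\eps\,|\theta/\eps|^3\big)\qquad(|\theta|\le c\eps).
\end{equation}
Letting $\theta\to0$ in \eqref{decay} shows that $V\ge cM/\eps$. Also, (a) gives
$M\eps\ge cz^2/W_0(z)$, and $W_0(z)\le1+\log(1/\eps)$. Together with
Lemma~\ref{ident} this yields
\begin{equation}\label{orders}
V\asymp g/\eps,\qquad \nu\asymp g\eps,\qquad \eps\ge\frac c{g\log g}.
\end{equation}

\section{Proof of Theorem~\ref{T2}}\label{S5}
\emph{We insert \eqref{gyz} into the positive sum \eqref{exact} and write the result as an
integral over $y$ involving the event $H=M$. The integral concentrates at $y=1$. We
evaluate it by a Gaussian local limit theorem when $g\eps$ is large, and by a Hankel
contour when $g\eps$ is bounded.}

\subsection{An integral formula}
Let $j=2g-3+s$. We have
\[
\frac{3^j(j-1)!\,(2a)!!}{(2a+2j)!!}=\Big(\frac32\Big)^j\int_0^1b^{j-1}(1-b)^a\,db
=z^j\int_0^{3/(2z)}y^{j-1}\Big(1-\frac{2zy}3\Big)^ady ,
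\]
and $j=\sum d_i-g$ when $H(d)=M$. By \eqref{gyz}, the term of \eqref{exact} indexed by $d$
is therefore
\[
\frac{3+O(1/g)}{\pi(4z)^g}\,(2g-3+l)\prod_iw_{\alpha_i}(d_i)z^{d_i}
\int_0^{3/(2z)}y^{2g-4+s}\Big(1-\frac{2zy}3\Big)^ady .
\]
All terms are positive, so we may sum them to get
\begin{equation}\label{RI}
R_g(\alpha)=\frac{3+O(1/g)}{\pi}\,\frac{(1-2z/3)^a}{(4z)^g}\prod_iW_{\alpha_i}(z)\cdot I,
\end{equation}
where
\[
I=\int_0^{3/(2z)}e^{\Psi(y)}\,\E_y\big[(2g-3+l)\mathbf 1_{H=M}\big]\frac{dy}{y^2},
\]
\[
\Psi(y)=(2g-2)\log y+a\log\big(1-\beta(y-1)\big)+\sum_i\log\big(1+p_i(y-1)\big).
\]
Each genus involves finitely many numbers $\langle d^*\rangle_g$, all positive. The
factor $3+O(1/g)$ thus lies between positive absolute constants for all $g\ge2$, and
Theorem~\ref{T2} reduces to the following statement.

\begin{proposition}\label{P1}
As $g\to\infty$, uniformly in $N$ and $\alpha$,
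\begin{equation}\label{I}
I\sim\sqrt{2\pi\Lambda(1-2z/3)}\;\frac{\nu^\nu e^{-\nu}}{M\,\Gamma(\nu)} .
\end{equation}
For each fixed $g\ge2$, both sides lie between positive constants depending only on $g$.
\end{proposition}

We start with the function $\Psi$. Lemma~\ref{ident} gives $\Psi(1)=\Psi'(1)=0$ and,
using $\log(1+x)\le x$,
\begin{equation}\label{psi}
\Psi(y)\le(2g-2)(\log y-y+1).
\end{equation}
Moreover $\Psi''(1)=-K$, and $|\Psi'''|\le CK$ on $|y-1|\le1/4$ because $\beta\le2$ and
$p_i\le1$.

On the event $H=M$ we have $l\le M$. By \eqref{psi}, the range $|y-1|>1/4$ contributes
$O(e^{-cg})$ to $I$. By \eqref{orders} this is negligible compared with the right side of
\eqref{I}. In the remaining range put $y=1+t/\sqrt K$. Then
\begin{equation}\label{gauss}
e^{\Psi(y)}\le e^{-ct^2},\qquad\text{and}\qquad e^{\Psi(y)}\to e^{-t^2/2}
\quad\text{for fixed $t$ as $g\to\infty$}.
\end{equation}
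To prove uniformity, it suffices to prove \eqref{I} along any sequence of data
$(g,\alpha)$ for which $g\to\infty$ and $M\eps$ has a limit $\nu_0\in[0,\infty]$. We may
pass to further subsequences freely.

\subsection{The case $\nu_0=\infty$}
By Fourier inversion,
\[
\sqrt V\,\P_y(H=M)=\frac1{2\pi}\int_{-\pi\sqrt V}^{\pi\sqrt V}
\E_ye^{\ii\xi(H-M)/\sqrt V}\,d\xi .
\]
By \eqref{decay}, \eqref{orders} and Bernoulli's inequality, the integrand is eventually
bounded by $1/(1+c\xi^2)$. In particular $\P_y(H=M)\le C/\sqrt V$ for $|y-1|\le1/4$.

Fix $t$. From \eqref{tilt} we get
\[
\E_yH-M=(1+o(1))\frac{Ut}{\sqrt K},\qquad
\Var_yh_i=\kappa_i\Var h_i+\kappa_i(1-\kappa_i)G_i^2 .
\]
Since $\Var h_i\ge q_iG_i^2$ and $\kappa_i-1=O(q_i|y-1|)$, it follows that
$\Var_yH\sim V$. The ratio $U^2/(KV)$ is bounded, and we may assume that it converges.
At $\theta=\xi/\sqrt V$ the error in \eqref{taylor} is $O(|\xi|^3/\sqrt{M\eps})$.
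Dominated convergence now gives
\[
\sqrt{2\pi V}\,\P_y(H=M)=\exp\Big(-\frac{U^2t^2}{2KV}\Big)+o(1).
\]

Under $\P_y$, the variable $l$ is a sum of independent indicators with mean
$\sum L_i+O(|t|\sqrt g)=O(g)$. By Bernstein's inequality it differs from $\sum L_i$ by
more than $g^{2/3}$ with probability $O(e^{-cg^{1/3}})$. This is negligible compared
with $V^{-1/2}\ge c/g$, so we may replace $2g-3+l$ by $\Lambda$. By \eqref{gauss},
dominated convergence in $t$, and \eqref{det},
\[
I\sim\frac\Lambda{\sqrt{2\pi KV}}\int_{\mathbb R}
\exp\Big(-\frac{t^2}2-\frac{U^2t^2}{2KV}\Big)dt
=\frac\Lambda{\sqrt{KV+U^2}}=\frac{\sqrt{\Lambda(1-2z/3)\,\nu}}M .
\]
As $\nu\to\infty$, Stirling's formula turns this into \eqref{I}.

\subsection{The case $\nu_0<\infty$}\label{small}
Now $z\to1$, and $\log(1/\eps)\sim\log M$ by \eqref{orders}. Let $v$ be the number of
holes of length zero and put $\mu=m+v/\log M$. Lemma~\ref{est}(a) shows that
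$\mu\asymp M\eps$ is bounded. Hence $N=O(\log g)$, and we may assume that the list of
positive lengths is constant along the sequence. From \eqref{W},
\[
\eps G_i\sim\eps^2G_i'\sim
\begin{cases}\alpha_i,&\alpha_i\ge1,\\ 1/\log M,&\alpha_i=0.\end{cases}
\]
Summing over $i$ gives $M\eps\sim\mu\sim\nu$.

Since $N=O(\log g)$ and $\beta\to2$, we have $2g-3+l\sim\Lambda\sim2g$, and $K\sim6g$ by
Lemma~\ref{ident}. The logarithm of the density of $\P_y$ is $O(N|t|/\sqrt g)$. So
\eqref{gauss} gives
\[
I=(1+o(1))\sqrt{2\pi\Lambda/3}\;\P(H=M)+O(e^{-cg}).
\]
The function $x^xe^{-x}/\Gamma(x)$ is $x$ times a positive continuous function on
$[0,\infty)$. It therefore remains to prove that
\begin{equation}\label{gamma}
\P(H=M)\sim\frac{\mu^\mu e^{-\mu}}{M\,\Gamma(\mu)} .
\end{equation}

We use the contour method of \cite{FO}, as applied to Stirling numbers in \cite{Hw}. By
\eqref{pgf},
\[
\P(H=M)=\frac{z^M\,[\zeta^M]\Phi(\zeta)}{\Phi(z)},\qquad
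\Phi(\zeta)=\prod_{i=1}^N\frac{1+z\varphi_{\alpha_i}(\zeta)}{1+z\varphi_{\alpha_i}(1-1/M)} .
\]
The function $\Phi$ is analytic off $[1,\infty)$. In the slit disc $|\zeta|\le2$, the
function $\varphi_0(\zeta)+\frac12\log(1-\zeta)$ is bounded and has a limit at $1$. Write
$\zeta=1+\xi/M$. A factor of $\Phi$ with $\alpha_i=0$ is then
\begin{equation}\label{factor}
1+O\Big(\frac{1+|\log|\xi||}{\log M}\Big)
\end{equation}
throughout the slit disc. It equals $1-(\log(-\xi)+o(1))/\log M$ locally uniformly in
$\xi\notin[0,\infty)$. A factor with $\alpha_i\ge1$ is bounded for $|\xi|\ge1$ and tends
locally uniformly to $(-\xi)^{-\alpha_i}$. Consequently $\Phi\to(-\xi)^{-\nu_0}$ locally
uniformly, and for $|\xi|\ge1$ the modulus of $\Phi$ is bounded by a fixed polynomial in
$|\xi|$.

Apply Cauchy's formula on a contour that surrounds the slit at distance $1/M$ and is
closed along $|\zeta|=2$. The circular part is exponentially small. On the rest,
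$|\zeta|^{-M-1}\le Ce^{-\operatorname{Re}\xi/2}$. By dominated convergence and Hankel's
formula,
\[
M\,[\zeta^M]\Phi\to\frac1{2\pi\ii}\int(-\xi)^{-\nu_0}e^{-\xi}\,d\xi=\frac1{\Gamma(\nu_0)} .
\]
If $\nu_0>0$, then also $\Phi(z)\to\nu_0^{-\nu_0}$ and $z^M\to e^{-\nu_0}$, which proves
\eqref{gamma}.

If $\nu_0=0$, then $m=0$, and we apply the same argument to $(\Phi-1)/\mu$. This function
tends to $-\log(-\xi)$. It is polynomially bounded for $|\xi|\ge1$, by \eqref{factor} and
the inequality $|(1+x)^v-1|\le v|x|e^{v|x|}$. The limiting integral is the derivative of
$1/\Gamma$ at $0$, which equals $1$, so $M[\zeta^M]\Phi\sim\mu$. Finally $z^M\to1$, and
\eqref{factor} at $\xi=-M\eps$ gives $\log\Phi(z)=O(\mu(1+|\log\mu|))\to0$. This proves
\eqref{gamma}, and completes the proof of \eqref{I}.

\subsection{Bounded genus}
In this subsection the constants may depend on $g$. By \eqref{orders}, $\eps\ge c$ and
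$\nu\asymp1$, so the right side of \eqref{I} is of order $1$. By \eqref{psi}, $I\le C$.
Since $\Psi$ is bounded on $|y-1|\le1/4$, it suffices to show that $\P_y(H=M)\ge c$ there.

Put $t_i=(2\alpha_i+1)z$. Lemma~\ref{est}(a) and $G_i\le M$ give $t_i\le C$ and
$G_i\asymp t_i^2$. Hence $1/q_i=W_{\alpha_i}(z)\le\eps^{-\alpha_i-1}\le C$. It follows that
\[
\P_y(h_i=0)\ge\max(c,1-CG_i)\ge e^{-CG_i},
\]
\[
\P_y(h_i=j)\ge c\,t_i^{j+1}\ge c\,G_i^j\qquad(1\le j\le M).
\]
At most $M$ of the $h_i$ are nonzero when $H=M$. Therefore
\[
\P_y(H=M)\ge c\sum_{j_1+\dots+j_N=M}\;\prod_iG_i^{j_i}\ge c\,\frac{M^M}{M!}.
\]
This proves Proposition~\ref{P1}, and with it Theorem~\ref{T2}. \qed

\subsection{Triangulations without boundary}
To prove Corollary~\ref{C1}, take all $\alpha_i=0$. Then \eqref{A} reads
$G_i=(3-2z)/(2\eps W_0)-3/2$, so $G(z)=M$ is the equation stated in the corollary. Using
this equation and \eqref{ode}, we find
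\[
\Lambda=\frac{kz^2}{3-2z},\qquad
zG'(z)=\frac{3k}{2(3-2z)}\Big(\frac{z^2}\eps-\frac MN\Big).
\]
We saw in Section~\ref{small} that bounded $\nu$ forces $N=O(\log g)$, so here
$\nu\to\infty$. The product of the first two fractions in \eqref{asym} is then equivalent
to
\[
\frac3\pi\sqrt{\frac{\Lambda}{zG'(z)}}=\frac{\sqrt6}\pi\Big(\frac1\eps-\frac M{Nz^2}\Big)^{-1/2}.
\]
Finally, Stirling's formula gives
$6k\,4^k(3k-2)!!/k!!\sim2\sqrt3\,(12\sqrt3\,k/e)^k$. Substituting into
$\tau(k,g)=6k\,T_g(0,\dots,0)/N!$ gives the result. \qed

\end{document}
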